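# Cyclic subsets of regular graphs far below the Dirac threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every n-vertex regular graph of at least polylogarithmic degree, the binary logarithm of the number of cyclic subsets equals the circumference up to o(n). Thus one Hamilton cycle forces (2−o(1))ⁿ cyclic subsets. The method also shows that connected vertex-transitive graphs of such degree have a cycle through (1−o(1))n vertices, an asymptotic form of Lovász's conjecture. For linear degree we prove the sharp bound conjectured by Draganić, Keevash and Müyesser.

## 1. Introduction

A set S ⊆ V(G) is *cyclic* if G[S] is Hamiltonian. Write Cyc(G) for the number of cyclic sets and circ(G) for the length of a longest cycle. A *p-random* set contains each element independently with probability p. Logarithms are binary, and n is always sufficiently large.

### Previous results

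I had no access to the literature. Attributions other than to the source paper are from memory.

Draganić, Keevash and Müyesser (DKM) solved a problem of Erdős and Faudree by showing that at least half of the subsets of an (n/2+1)-regular n-vertex graph are cyclic. They asked what happens at smaller degree d, assuming high connectivity or, as Scott suggested, Hamiltonicity. For d = cn they conjectured that the proportion of cyclic sets is $\Omega(n^{-k/2})$, where k = ⌊1/(2c)⌋.

Below the Dirac threshold, the bounds I know are exponentially smaller than 2ⁿ. Kim, Liu, Sharifzadeh and Staden proved Komlós's conjecture, which gives about $2^{d+1}$ cyclic sets. I recall a preprint of Liu, Niu, Wang and Yan giving $(q-o(1))2^{n/q}$, with q = ⌊n/(d+1)⌋, for regular graphs of linear degree d < n/2. Neither result assumes connectivity.

Lovász's conjecture says that connected vertex-transitive graphs have Hamilton paths. Hamiltonicity is known for linear degree (Christofides, Hladký and Máthé) and for Cayley graphs of degree at least $n^{1-c}$ (Bedert, Draganić, Müyesser and Pavez-Signé). For arbitrary degree, Babai's cycle length Ω(√n) was improved in several steps to $n^{2/3-o(1)}$ (Bucić, Christoph, Pokrovskiy and Steiner), and I recall an announcement of $n^{1-o(1)}$. The nearly spanning and spanning results I know at polylogarithmic degree (Letzter, Methuku and Sudakov; Bradač and Janzer) assume expansion.

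### New results

**Theorem 1.** If G is d-regular on n vertices and d ≥ (log n)⁴⁰⁰, then
$$|\log \operatorname{Cyc}(G)-\operatorname{circ}(G)|\le nd^{-1/50}.$$
In particular, if G is Hamiltonian then Cyc(G) = (2−o(1))ⁿ. In that case almost every subset becomes cyclic after changing $O(nd^{-1/40})$ vertices.

**Theorem 2.** Every connected vertex-transitive graph on n vertices with degree d ≥ (log n)⁴⁰⁰ has a cycle of length $(1-O(d^{-1/40}))n$. Consequently it has (2−o(1))ⁿ cyclic subsets.

**Theorem 3.** Fix c > 0 and 0 < p < 1. Let G be d-regular on n vertices with d ≥ cn, and put k = ⌊n/(2d)⌋. If G is Hamiltonian or ⌈4c⁻³⌉-connected, then a p-random set is cyclic with probability $\Omega_{c,p}(n^{-k/2})$.

If moreover d = cn and this probability is $O(n^{-k/2})$, then deleting O(1) vertices leaves a graph with k bipartite components.

Theorem 3 proves the DKM conjecture under either hypothesis. It is uniform in d, so its case k = 0 contains the Erdős–Faudree statement, though without DKM's optimal constant.

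The main tool for Theorem 1 is the following.

**Theorem 4.** In a d-regular n-vertex graph, every edge set X that lies on a cycle lies on a cycle of length $O(|X|\log^8 n+(n/d)\log^{16}n)$.

### Sharpness

Let n be even and k = ⌊n/(2d)⌋ ≥ 1. Take k Hamiltonian d-regular bipartite graphs with n vertices in total. Delete an edge aᵢbᵢ of a Hamilton cycle in each, and add the edges bᵢaᵢ₊₁ cyclically. The result is regular and Hamiltonian, and every cyclic set is balanced in each of the k blocks. So Theorem 3 has the right order of magnitude, and the error in Theorem 1 can be Ω((n/d) log d).

Minimum degree cannot replace regularity. Join a matching of r edges completely to r independent vertices. This graph is Hamiltonian. However, all but an exponentially small proportion of its subsets meet about 3r/4 matching edges and contain about r/2 of the other vertices, so they are not cyclic.

### Tools

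Besides textbook results, we use three theorems.

* **Linear arboricity** (Alon; see Alon and Spencer, *The Probabilistic Method*, Chapter 5). A graph of maximum degree at most Δ decomposes into $\Delta/2+O(\Delta^{4/5})$ linear forests.
* **Weak regularity** (Frieze and Kannan, 1999). Any partition of V(G) into O(1) sets has a refinement into at most log n classes Kᵢ, with densities $d_{ij}$, such that $e(Z,Z')=\sum d_{ij}|Z\cap K_i||Z'\cap K_j|+o(n^2)$ uniformly in Z and Z′.
* **Robust expanders** (Kühn, Osthus and Treglown, 2010). For each η > 0, all sufficiently small τ > 0, all 0 < ν ≤ τ and large N, the following holds. Suppose an N-vertex digraph has all in- and outdegrees at least ηN. Suppose also that whenever τN < |Z| < (1−τ)N, at least |Z|+νN vertices have at least νN inneighbours in Z. Then the digraph is Hamiltonian.

Put ℓ = ⌈log n⌉. Write ∂W for the number of edges leaving W. A *fractional matching* is a nonnegative edge weighting with total weight at most 1 at each vertex.

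## 2. Joining paths through trees

Among any three ends of disjoint paths, two belong to different paths. This lets us build cycles without linking prescribed pairs of vertices.

**Lemma 5.** Let Δ ≥ 3 and s = Δℓ. In a graph on at most n vertices, take a nonempty family 𝒫 of paths, each with at least one edge, and trees T₁,…,Tₛ of maximum degree at most Δ, all vertex-disjoint. Suppose each end of each path has a *link* to each tree, meaning a path whose interior avoids 𝒫 and all the trees. Suppose links from different ends are vertex-disjoint.

Then the union of the paths, trees and links contains a cycle that includes every member of 𝒫 and at least one link.

*Proof.* Suppose q ≥ 2 paths remain. In the next unused tree, mark the 2q vertices where their links arrive, and root the tree. Repeatedly remove the subtree below a lowest vertex whose subtree has at least three marks. Each removed subtree has at most 2Δ+1 marks, so we obtain at least (2q−2)/(2Δ+1) disjoint subtrees.

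Treat these in turn. In each, two marks belong to different current paths. Join those paths through their links and the subtree.

One tree thus multiplies q−1 by at most 1−2/(2Δ+1). After s−1 trees a single path remains. Close it through the last tree. ∎

The next lemma and its proof follow Censor-Hillel, Ghaffari and Kuhn.

**Lemma 6.** If J is ℓ⁶-connected and has at most n vertices, then a 1/(6ℓ)-random set induces a nonempty connected graph with probability at least 1−1/n.

*Proof.* Expose the set as a union of independent ρ-random sets $R_0,\dots,R_\ell$, where ρ ≥ 1/(7ℓ²). With probability $1-n^{-\omega(1)}$, every vertex has a neighbour in R₀.

Let K be a component of the graph induced by the vertices exposed so far, and suppose there is another component. Take ℓ⁶ internally disjoint paths from a vertex of K to a vertex of another component. On each, consider the last vertex in K ∪ N(K) and its successor. The successor lies in or has a neighbour in another component. So selecting at most two internal vertices of this path joins K to another component.

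The next round therefore fails to merge K with probability at most $(1-\rho^2)^{\ell^6}=n^{-\omega(1)}$. New vertices create no new components. Hence, with the required probability, each round halves the number of components until one remains. ∎

## 3. Rerouting a cycle

An *ear* of a cycle C is a path with two distinct ends on C that shares no edge or other vertex with C. Put Λ = 100ℓ⁸.

**Lemma 7.** Let C be a cycle in an n-vertex graph. Fix m vertex-disjoint subpaths, called *threads*, each with at most Λ vertices. Suppose there are more than ℓ⁸m vertex-disjoint ears, each joining two different threads, with no two joining the same pair.

Then the union of C and the ears contains a cycle that uses at least one ear and every edge of C outside the threads.

*Proof.* We will delete some threads and reconnect the loose ends. Some deleted threads will collect and pair these ends. The others will supply the trees for Lemma 5.

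**Step 1: a core and levels.** The ears define a simple graph Γ on the threads, with maximum degree at most Λ. Choose a minimal nonempty set 𝒯 of threads with
$$e(\mathcal T)>\ell^7t\log t,\qquad t=|\mathcal T|.$$
Ignore all other threads and their ears. By minimality, every nonempty A ⊆ 𝒯 with |A| ≤ t/2 satisfies
$$e(A,\mathcal T\setminus A)>\ell^7|A|\log(t/|A|)\ge\ell^7|A|.\tag{1}$$

Along each thread, mark the first ℓ⁵ and last ℓ⁵ ears. Let Γ′ be the graph of ears marked by neither of their threads. We claim that Γ′[𝒯₀] is ℓ⁶-connected for some 𝒯₀ of size greater than t/2.

Suppose not. While more than t/2 threads remain, we can remove a nonempty set of at most half of them that has fewer than ℓ⁶ Γ′-neighbours among the rest. This partitions 𝒯 into sets of size at most t/2, with at most ℓ⁶t edges of Γ′ between them. Minimality then gives
$$e(\mathcal T)\le\ell^7t(\log t-1)+\ell^6t+2\ell^5t,$$
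a contradiction.

Call 𝒯₀ the *core*, or level 0. Level i+1 consists of the remaining threads with at least ℓ⁷/2 neighbours in levels 0,…,i. By (1), it contains at least a fraction ℓ⁷/(2Λ) = 1/(200ℓ) of the remaining threads. So at most 200ℓ² levels exhaust 𝒯.

**Step 2: assigning roles.** Partition each thread into four consecutive subpaths, called *quarters*, as follows.

* A non-core thread has at least 4ℓ² ears to one lower level. Give each quarter at least ℓ² of them, and call this level the quarter's *target*.
* For a core thread, give each quarter at least ℓ⁵ ears of Γ′[𝒯₀]. These quarters have no target.

A core thread also has two *extremities*: the shortest initial and final subpaths meeting ℓ⁵ ears each. The rest is its *middle*, which meets all its ears in Γ′. Each extremity has at least ℓ² ears to one level, which we call its target.

Independently for each core thread, make it a *collector* with probability 1/2, and otherwise put it in one of 3ℓ *layers*, chosen uniformly. All non-core threads are collectors.

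For each collector, choose its first two or last two quarters, independently and uniformly, as its *body*. The other two quarters are its *tips*, and the one next to the body is its *inner tip*. The tips of a layer thread are its extremities.

A given ear lands in the body of a given one of its threads with probability at least 1/4, independently for different threads. By Chernoff's bound and Lemma 6, we can fix the choices so that:

(a) each layer is nonempty and connected in Γ′;

(b) each tip with a target has ears to the bodies of at least ℓ²/8 collectors in that level;

(c) each tip of a core collector has an ear of Γ′ to every layer.

By (a), the middles in each layer, together with suitable ears, form a tree of maximum degree at most 3. These 3ℓ trees are disjoint. We leave them unused until Step 4.

**Step 3: moving all ends to core collectors.** Delete from C the edges and interior vertices of the threads in 𝒯. This leaves disjoint paths, each with at least one edge, whose ends are exactly the ends of those threads. We extend and join these paths without closing a cycle. The two ends of a current path are *partners*.

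Throughout, each end lies in a tip or in the body of an unprocessed collector, and is the only used vertex of that tip or body. The end in a body is the collector's *own end*. Inner tips of unprocessed collectors are unused.

Process the levels from highest to lowest. When level j begins, call an end *waiting* if it lies in a tip with target j. We will *serve* every waiting end, either by joining it to another end or by moving it to the inner tip of a level-j collector. Such an inner tip has a lower target or no target.

A waiting end *sees* a level-j collector if its tip has an ear to that collector's body. Give the end weight (4/3)ⁱ, where i is the number of processed collectors it sees. We will ensure that the total weight of waiting ends never increases. It is then always at most n, so i ≤ 3ℓ. By (b),

> (∗) every waiting end sees at least two unprocessed collectors.

For an unprocessed level-j collector Q, let w(Q) be the total weight of waiting ends that see Q. A waiting end is the partner of at most one own end. By (∗) and averaging, we can choose Q so that the partner of its own end contributes at most w(Q)/2 to w(Q).

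To process Q, make a list that starts with its own end. Then list the waiting ends that see Q, omitting the partner of its own end, in the order in which their ears meet the body. While at least two entries remain, consider the first two.

* If they are not partners, join them through their tips, their ears and the intervening part of the body. (The own end needs no tip or ear.) Remove both from the list.
* If they are partners, remove the lighter one from the list, breaking ties arbitrarily. It remains waiting.

If one entry is left, extend it along the body to the inner tip.

The parts of the body used are disjoint, and the own end never falls under the second rule. Whenever that rule passes over an end, its partner, which is at least as heavy, is served in the next step. So we serve at least half the listed weight, and hence at least w(Q)/4.

The unserved ends that see Q have total weight at most 3w(Q)/4, and their weights are multiplied by 4/3. Thus the total weight does not increase. When the whole level has been processed, (∗) shows that no end is waiting.

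**Step 4: closing the cycle.** Now every end lies in its own tip of a core collector. By (c), these tips and their ears give links to all 3ℓ trees, disjoint for different ends. Apply Lemma 5 with Δ = 3. The resulting cycle uses a link, and therefore an ear. ∎

**Proof of Theorem 4.** Let C be a shortest cycle containing X, and let N be its length. Delete X and at most ⌈N/Λ⌉ further edges to obtain m ≤ |X|+N/Λ+1 threads, each with at most Λ vertices.

Take a maximal family of vertex-disjoint ears of length at most 2, subject to two conditions: they join distinct pairs of distinct threads, and all their ends are pairwise at distance at least 3 along C. Let t be its size.

A cycle in the union of C and these ears that uses r ≥ 1 ears omits r arcs of C, each of length at least 3. It is therefore shorter than C. So Lemma 7 gives t ≤ ℓ⁸m.

Call a vertex *blocked* if it is interior to a chosen ear or within distance 2 along C of the end of one. At most 11t vertices are blocked. The set A of unblocked vertices of C has size at least N−10t.

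For v ∈ A, let F(v) consist of its thread, the threads joined to that thread by chosen ears, and the vertices within distance 2 of v along C. Then |F(v)| ≤ 2Λ². By maximality, a vertex of A∖F(v) is not adjacent to v and shares with v no unblocked neighbour outside C.

Hence every unblocked vertex of G has at most 2Λ² neighbours in A. Counting edges at A gives
$$d(N-10t)\le 11td+2\Lambda^2n.$$
So N ≤ 21ℓ⁸(|X|+1) + 0.21N + 2Λ²n/d, which proves the theorem. ∎

## 4. Nearly spanning cycles

In Sections 4 and 5, G is d-regular with vertex set V, and d ≥ (log n)⁴⁰⁰. Put
$$\theta=d^{-1/40},\qquad \rho=\theta^2 .$$
Note that θℓ⁹ = o(1).

Call a nonempty W ⊆ V *cohesive* if G[W] has minimum degree at least d/9 and has a fractional matching x with the following property. Every partition of W into two sets of size at least √d has crossing weight at least θ⁻⁵.

**Lemma 8.** Let W be cohesive and let R ⊆ W be ρ-random. With probability at least 1−1/n, the graph G[R] has a spanning tree of maximum degree at most ℓ².

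*Proof.* Write R as a union of independent sets $R_0,\dots,R_\ell$. Here R₀ is (ρ/2)-random, and the others are ρ′-random with ρ′ ≥ ρ/(2ℓ). With probability $1-n^{-\omega(1)}$, each vertex of W has at least ρd/20 neighbours in R₀ and at most 2ρd in R.

Let each vertex of R₀ choose 4ℓ independent uniform neighbours in R₀. Let every other vertex of W choose one. The chosen edges form a graph F on W.

A given set of a ≤ √d vertices of R₀ makes all its choices internally with probability at most $2^{-4\ell a}$. So, except with probability O(n⁻³), every component of F has more than √d vertices. Given the sets Rᵢ, each vertex is chosen at most 160ℓ times in expectation by vertices of R. Thus F[R] has maximum degree at most ℓ²/2 with probability $1-n^{-\omega(1)}$.

For i ≥ 1, form Eᵢ by keeping each edge e of G[Rᵢ] independently with probability $x_e$. Expected degrees in ⋃Eᵢ are at most ℓ. So its maximum degree is also at most ℓ²/2 with probability $1-n^{-\omega(1)}$.

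Condition on $F\cup E_1\cup\dots\cup E_{i-1}$, and consider a component that is not all of W. The expected number μ of edges of Eᵢ leaving it is at least $\theta^{-5}\rho'^2\ge\ell^7$. Since x is a fractional matching, the joint probabilities of ordered pairs of distinct adjacent edges in this cut sum to at most 2ρ′μ. By Janson's inequality, no edge leaves with probability at most $e^{-\mu/2}$.

Thus each round halves the number of components, and F ∪ ⋃Eᵢ is connected. Its vertices outside R are leaves. Delete them and take a spanning tree. ∎

Call S ⊆ V *uniform* if, for some p ∈ {1/2, 1}, every vertex has (p ± θ⁵)d neighbours in S. The set V is uniform. By Chernoff's bound, so are almost all of its subsets.

**Lemma 9.** Let W be cohesive and S uniform. Let P be a path outside W whose two distinct ends each have at least d/9 neighbours in W. Then some cycle contains P, and its remaining vertices form a set S* ⊆ W with
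$$|S^*\triangle(S\cap W)|=O(\theta|W|+\theta^{-4}\partial W/d).$$
Also, if V is cohesive then circ(G) = n−O(θn).

*Proof.* Choose disjoint sets $R_1,\dots,R_{\ell^3}\subseteq V$, each ρ-random, by assigning vertices independently. Let R be their union, and put q = p(1−ℓ³ρ) ≥ 1/3. By Lemma 8 and Chernoff's bound, we can arrange that:

* each G[Rⱼ∩W] has a spanning tree of maximum degree at most ℓ²;
* |R∩W| ≤ θ|W|;
* each vertex of W, and each end of P, has at least ρd/10 neighbours in every Rⱼ∩W;
* every vertex has (q ± 2θ⁵)d neighbours in S∖R.

Put S′ = (S∩W)∖R. The graph G[S′] has maximum degree at most (q+2θ⁵)d and at least ((q−2θ⁵)d|S′|−∂W)/2 edges. Taking the largest forest in the linear arboricity theorem, we partition S′ into O(θ⁵|W|+∂W/d) paths.

Cut these into paths of ⌈θ⁻⁴⌉ vertices, discarding remainders. At each end, independently remove a number of vertices chosen uniformly from {0,…,⌈θ⁻³⌉−1}. Altogether we lose O(θ|W|+θ⁻⁴∂W/d) vertices.

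A given vertex is now an end with probability at most θ³. By Chernoff's bound, we can ensure that every vertex has at most 2θ³d neighbours among these ends.

Add P to the family of paths. Each end has at least ρd/10 neighbours in Rⱼ∩W, and each vertex is adjacent to at most 2θ³d+2 ≤ ρd/10 ends. By Hall's theorem, the ends can be matched into Rⱼ∩W for every j. Lemma 5 with Δ = ℓ² gives the required cycle.

For the last assertion, use the same argument with S = W = V and without P. ∎

**Proof of Theorem 2.** We show that V is cohesive. Lemma 9 then gives the cycle. The count of cyclic sets follows from Theorem 1, proved independently below.

Let Q be a maximal set of vertices at pairwise distance at least 3. Then |Q| ≤ n/d, and every vertex is within distance 2 of Q. Since G is connected, so is the graph on Q that joins vertices at distance at most 5. Hence Q lies in a connected subgraph with at most 5n/d edges.

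Let Z be a (2/√d)-random set. Attach each vertex of Z to this subgraph using at most two edges. The resulting connected graph T has at most 5n/√d edges in expectation.

Let g be an independent uniformly random automorphism, and put $y_e=\mathbb P(e\in gT)$. By transitivity, the total y-weight is the same at every vertex, so it is at most 10/√d. Thus x = (√d/10)y is a fractional matching.

The set gZ is again (2/√d)-random. So it meets both sides of any given cut with sides of size at least √d with probability at least 1−2e⁻² > 1/2. In that event gT crosses the cut. The cut therefore has x-weight at least √d/20 ≥ θ⁻⁵. ∎

## 5. Proof of Theorem 1

Let x be a fractional matching of G with $x_e\ge1/(2d)$ for every edge. Call Y a *φ-expander* if x(A,Y∖A) ≥ φ|A| whenever A ⊆ Y and |A| ≤ |Y|/2. We use a standard decomposition.

**Lemma 10.** Suppose G[Y] has minimum degree at least 3δ, where δ ≥ d/9, and let Z ⊆ Y. Then Y∖Z contains disjoint φ-expanders, each inducing minimum degree at least δ, that cover all but O(|Z|+φℓ|Y|) vertices of Y. The total weight between them is at most φℓ|Y|.

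*Proof.* Start with the single piece Y∖Z. Repeatedly either split a piece along a cut violating expansion, or discard a vertex with fewer than δ neighbours in its piece.

Charge each split to its smaller side. A vertex is charged at most ℓ times, so the total weight cut is at most φℓ|Y|. This accounts for at most 2dφℓ|Y| edges.

Suppose r vertices are discarded. When discarded, each has more than 2δ edges that go to Z, were cut in a split, or go to a vertex previously discarded from its piece. Hence
$$2\delta r\le d|Z|+4d\phi\ell|Y|+\delta r.\qquad∎$$

**Proposition 11.** For every cycle H in G there is a set U such that |V(H)∖U| = O(θn) and ∂U = O(θ⁵dn), with the following property. For every uniform S, some cyclic set differs from S∩U in O(θn) vertices.

*Proof.* **Clusters.** Let M be a maximum matching of H. Put
$$x_e=\frac1{2d}+\frac12\mathbf 1_{e\in M}.$$
Apply Lemma 10 to V with Z = ∅, δ = d/3 and φ = θ⁶. Call the resulting sets *clusters*.

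Edges not inside a cluster have total weight O(θ⁵n). Hence ∑∂Y = O(θ⁵dn), summed over clusters Y, and all but O(θ⁵n) edges of M lie inside clusters.

Call Y *rich* if it contains at least θ|Y| edges of M. Let U be the union of the rich clusters. It satisfies the first two assertions.

**A short cycle visiting the rich clusters.** Put σ = θ¹², and choose a σ-random X ⊆ M. By Chernoff's bound, we may assume that:

* |X| ≤ σn;
* each rich Y contains at least σθ|Y|/2 edges of X;
* every vertex has at most 4σd neighbours in V(X).

By Theorem 4, X lies on a cycle C of length at most θ¹¹n.

**Most of each cluster survives.** Apply Lemma 10 to each rich Y, with Z = Y∩V(C), δ = d/9 and φ = θ¹². The resulting pieces are cohesive, because θ¹²√d ≥ θ⁻⁵. The edges lying inside rich clusters but not inside pieces have total weight O(θ¹¹n).

Let $W_Y$ be a largest piece in Y, or the empty set if there is none. Put $B=\bigcup(Y\setminus W_Y)$, over rich Y. Every other piece in Y, and every uncovered singleton, has size at most |Y|/2. Applying the θ⁶-expansion of Y to these sets gives θ⁶|B| = O(θ¹¹n). Thus
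$$|B|=O(\theta^5n),\qquad \sum_Y\partial W_Y=O(\theta^5dn).\tag{2}$$

Call an edge of X inside a rich Y *spoiled* if one of its ends has fewer than d/9 neighbours in $W_Y$. That end has at least 2d/9 neighbours in B. So at most 18σ|B| edges are spoiled. The rich clusters in which every X-edge is spoiled therefore have total size at most 36|B|/θ = O(θ⁴n).

**Filling the clusters.** Treat each other rich cluster Y in turn. Delete one of its unspoiled X-edges from the current cycle, and apply Lemma 9 to the resulting path and $W_Y$. This is possible because the sets $W_Y$ are disjoint and avoid C.

By (2), the final vertex set differs from S∩U in at most
$$|C|+|B|+O(\theta^4n)+O\Big(\theta n+\theta^{-4}\sum_Y\partial W_Y/d\Big)=O(\theta n)$$
vertices. ∎

**Proof of Theorem 1.** Put ε = θ log(1/θ). There are $2^{O(\varepsilon n)}$ sets of size O(θn).

For the lower bound, apply Proposition 11 to a longest cycle. Then |U| ≥ circ(G)−O(θn). At least half of all subsets are uniform, so they have at least $2^{|U|-1}$ distinct intersections with U. Each intersection is within O(θn) changes of a cyclic set. Hence
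$$\log\operatorname{Cyc}(G)\ge\operatorname{circ}(G)-O(\varepsilon n).$$
If G is Hamiltonian, then U misses only O(θn) vertices, which gives the last assertion of the theorem.

For the upper bound, take any cycle H and its set U. Using S = V shows that |U| ≤ circ(G)+O(θn).

Let U₀ be a 1/(θd)-random subset of U, and let N(U₀) be the set of vertices with a neighbour in U₀. Then
$$\mathbb E|U_0|\le\theta n,\qquad
\mathbb E|N(U_0)\triangle U|\le\frac{\partial U}{\theta d}+\frac{2\partial U}{d}+ne^{-1/(2\theta)}=O(\theta n).$$
The middle term bounds the number of vertices of U with fewer than d/2 neighbours in U.

So there is a set U₀ of size O(θn) for which |N(U₀)| ≤ circ(G)+O(θn) and |V(H)∖N(U₀)| = O(θn). We can specify V(H) by giving U₀, a subset of N(U₀), and the remaining O(θn) vertices. Therefore
$$\log\operatorname{Cyc}(G)\le\operatorname{circ}(G)+O(\varepsilon n).$$
Finally, $\varepsilon=o(d^{-1/50})$. ∎

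## 6. Proof of Theorem 3

It suffices to show that every sequence of graphs satisfying the hypotheses, with n → ∞, has a subsequence satisfying the conclusions. We pass to subsequences freely, and assume k is constant.

Steps 1–3 follow the robust component method of Kühn, Lo, Osthus and Staden. Step 4 is related to the balancing argument of Gruslys and Letzter.

### Step 1: structure

Choose m maximal such that, along a subsequence, V has a partition into m *parts* of size Ω(n) with o(n²) edges between them. Each part has at least d−o(n) vertices, so m ≤ 1/c. By maximality, a subset of a part with boundary o(n²) cannot both contain and miss Ω(n) vertices of that part.

We may assume that each part is either o(n²)-close to bipartite or Ω(n²)-far from bipartite. Call the former parts *bipartite*, and let their sides be Aᵢ, Bᵢ for 1 ≤ i ≤ b. A *cell* is a side or a non-bipartite part. For a cell Y, let Y* be the opposite side if Y is a side, and Y itself otherwise.

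All but o(n) vertices of each cell Y have d−o(n) neighbours in Y*. Move each remaining vertex to a cell Y for which it has at least d/(2m) neighbours in Y*.

Call an edge *normal* if it joins some Y to Y*. Every vertex now lies in at least d/(3m) normal edges. The graph F of other edges has o(n²) edges. By regularity, |Y| = |Y*|+o(n) ≥ d−o(n).

We claim the following expansion property.

> **(E)** For every τ > 0 there is ν > 0 such that e(Z,Z′) ≥ νn² whenever Z ⊆ Y and Z′ ⊆ Y* have size at least τn and |Z|+|Z′| ≥ |Y|−νn.

Otherwise, along a subsequence, all but o(n²) edges at Z go to N = Y*∖Z′, where |N| ≤ |Z|+o(n). By regularity, all but o(n²) edges at N go to Z. So Z∪N and Z∩N both have boundary o(n²). Consequently Z∪N covers almost all of the part, and |Z∩N| = o(n).

In a bipartite part this is impossible, since Z∪N misses Z′. In any other part it gives an almost bipartition, also a contradiction.

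Let S be p-random. Apply weak regularity to the partition into cells. Call S *typical* if it meets each class, and each set N(v)∩Y, in its expected number of vertices up to $n^{2/3}$. This fails with probability $e^{-\Omega(n^{1/3})}$.

For typical S, the cells Y∩S also satisfy (E). Indeed, given subsets of these cells, choose subsets of the original cells whose intersections with each class are 1/p times as large, up to $O(n^{2/3})$. The corresponding edge counts differ by the factor p², up to o(n²).

Property (E) and the linear minimum normal degree both survive deleting o(n) vertices from S. Apply (E) with Z′ the set of vertices having fewer than νn neighbours in Z. It shows that if Z contains and misses Ω(n) vertices of its cell, then |Z|+Ω(n) vertices of the partner cell have Ω(n) neighbours in Z.

Thus, after any such deletion, the normal graph in each part has bounded diameter. In a bipartite part with equal sides, it also has a perfect matching by Hall's theorem.

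### Step 2: a criterion for Hamiltonicity

Define χ(v) ∈ ℤᵇ to be the i-th unit vector on Aᵢ, its negative on Bᵢ, and zero on non-bipartite parts. Extend χ additively to vertex sets. For a subgraph J, put $\chi(J)=\sum_v\deg_J(v)\chi(v)$. Normal edges contribute zero, so regularity gives
$$\chi(F)=d\chi(V).\tag{3}$$

Given a linear forest L without isolated vertices, form a multigraph on the parts. Each path of L gives one edge, joining the parts that contain its ends. Call L *admissible* if this multigraph has an edge, is connected, and has all degrees even. In that case χ(L) has even coordinates.

**Claim.** If S is typical, and G[S] contains an admissible L with o(n) edges and χ(L) = 2χ(S), then S is cyclic.

*Proof.* An Euler tour arranges the paths of L cyclically. The gaps between consecutive paths have both ends in one part, and each part has a gap. Greedily fill all but one gap in each part with normal paths of bounded length. This uses o(n) vertices and preserves χ(L).

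It remains to fill the last gap u,v in each part using all its unused vertices of S.

In a non-bipartite part, direct the normal edges on the unused vertices both ways. Add one vertex whose outneighbours are the unused neighbours of u and whose inneighbours are those of v. By Step 1, the robust expander theorem applies and gives the required path.

In a bipartite part, extend by a normal edge if necessary so that u and v lie on opposite sides. The equation χ(L) = 2χ(S) now says that the unused sides have equal size. Take a perfect matching between them and add the formal edge uv.

Form a digraph on these matching edges aⱼbⱼ, with an arc j → j′ when $b_ja_{j'}$ is an edge. The robust expander theorem again applies. It gives a spanning alternating cycle through uv, and hence the required path. ∎

### Step 3: a bounded admissible forest

We find an admissible L₀ in G with O(1) edges.

Suppose G is ⌈4c⁻³⌉-connected. By König's theorem, every division of the parts into two nonempty families is crossed by a matching of size at least 4m³. So the pairs of parts joined by matchings of size 4m form a connected graph. Greedily take two disjoint edges for each edge of a spanning tree.

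Suppose instead that G has a Hamilton cycle H. We may assume that the matching number between each pair of parts is bounded or tends to infinity. The unbounded pairs divide the parts into connected *groups*.

The edges between groups have a bounded vertex cover, so H contains only O(1) of them. Take these edges of H. They form a linear forest, and following H shows that its multigraph on the groups is connected with even degrees.

In each group, take a spanning tree of unbounded pairs. Add one or two new disjoint edges for each tree edge so that all parts get even degree. This is possible because each group contains an even number of parts of odd degree.

In either case, add one disjoint normal edge to ensure that L₀ is nonempty.

### Step 4: balancing

We need a standard rounding fact. Suppose y is a fractional matching in a bipartite graph on O(n) vertices, and each edge carries a bounded vector $a_e\in\mathbb R^r$, with r fixed. Then some matching has vector sum $\sum y_ea_e+O(\sqrt n)$.

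To see this, use integrality of the bipartite matching polytope and Carathéodory's theorem to write the target as a convex combination of the sums of r+1 matchings. By induction, it suffices to combine two matchings. Delete O(√n) edges so that the components of their union have size O(√n). Give each component its own mixing coefficient in [0,1], subject to preserving the vector sum. An extreme solution has at most r nonintegral coefficients. Round these.

Let μ be the largest size of a matching of edges e with χ(e) ≠ 0. We prove
$$\mathbb P(S\text{ is cyclic})=\Omega\big((1+\min\{\mu,\sqrt n\})\,n^{-b/2}\big).\tag{4}$$
If μ is bounded, put M = ∅. Otherwise assume μ → ∞, and fix a matching M of Θ(min{μ,√n}) such edges, avoiding L₀ and all joining the same pair of cells (possibly a cell to itself).

Choose a constant t ≥ 2 with (1−1/(3m))(t+1)/(t−1) < 1. Colour the vertices independently and uniformly with 0,…,t, and let R be colour class 0. Expose the colours and S∖R.

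Let F′ consist of the edges of F[S∖R] that join consecutive colours, directed towards the higher colour. An edge of F belongs to F′ with probability q = 2p²(t−1)/(t+1)². Give each edge of F′ weight w = 2p/(qd).

By (3), wχ(F′) has mean 2pχ(V). Each coordinate has variance O(n), since only O(n³) pairs of edges intersect. Also, V(L₀) ⊆ S∖R has probability bounded away from zero. By Chebyshev's and Chernoff's inequalities, the following hold together with probability Ω(1), for sufficiently large constants in the O-terms:

* V(L₀) and Ω(|M|) edges of M lie in S∖R;
* R has Ω(n) vertices in every cell;
* wχ(F′) = 2pχ(V)+O(√n) and χ(S∖R) = pχ(V∖R)+O(√n);
* every vertex has total inweight at most 1 and total outweight at most 1.

The last property uses the choice of t and the bound Δ(F) ≤ (1−1/(3m))d. Fix such an outcome.

Split each vertex into an in-copy and an out-copy, and apply the rounding fact with $a_e=(\chi(e),1)$. Since F′ is acyclic as a digraph, we obtain a linear forest L₁ ⊆ F′ with o(n) edges and χ(L₁) = 2pχ(V)+O(√n).

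Delete from L₁ the edges meeting L₀ or M. Delete O(1) more so that it has an even number of edges between each pair of distinct parts.

Let L consist of L₀, L₁ and any even number of the edges of M lying in S∖R. Every such L is admissible. These choices give Ω(1+|M|) distinct values of χ(L), each equal to 2pχ(V)+O(√n).

For each choice, the equation χ(L) = 2χ(S) prescribes an integer value of χ(S∩R) within O(√n) of its mean pχ(R). The b coordinates of χ(S∩R) are independent differences of binomial variables with Θ(n) trials. By the local limit theorem, each prescribed value has probability $\Omega(n^{-b/2})$.

Sum over these values and subtract the probability that S is not typical. The Claim then gives (4).

### Step 5: the exponent

If b ≤ k, then (4) proves the required bound.

If b > k, then n < 2bd ≤ n+o(n). Hence b = k+1 and all parts are bipartite, so every edge e of F has χ(e) ≠ 0. We show that μ = Ω(√n), extending a vertex-cover count of DKM.

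Let Z be a minimum vertex cover of F, of size z ≤ 2μ. We may assume z ≤ √n. For each cell put $a_Y=\max\{0,d-|Y\setminus Z|\}$, and let $a=\sum a_Y$. Then
$$z+1\le 2bd-n+z\le a=o(n).$$
Every vertex of Y∖Z has at least $a_{Y^*}$ neighbours in Z. Therefore
$$dz\ge\sum_Y(d-a_Y)a_{Y^*}\ge da-a^2\ge d(z+1)-(z+1)^2 .$$
Thus z+1 ≥ √d, and (4) again gives $\Omega(n^{-k/2})$.

Finally, suppose d = cn. Then 2bd ≤ n+o(n) implies b ≤ k. If the probability is $O(n^{-k/2})$, then (4) forces b = k and μ = O(1). Every non-normal edge e meeting a bipartite part has χ(e) ≠ 0. So deleting at most 2μ vertices removes all such edges and leaves at least k bipartite components. ∎

## 7. What remains open

The exponents in Theorems 1 and 2 are not optimised. The proofs do need polylogarithmic degree, and I have not proved either theorem for arbitrary d → ∞. Theorem 2 gives a nearly spanning cycle and does not settle Lovász's conjecture itself. In view of Theorem 3, it is natural to ask whether every Hamiltonian d-regular graph has at least $2^{n-O((n/d)\log d)}$ cyclic subsets.
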